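\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Sol}{{\mathcal S}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}

\begin{document}

\title[The poles of the first Painlev\'e transcendents]{The poles of the first Painlev\'e transcendents:\\ enumeration, monodromy and location}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a global description of the poles of all solutions of $y''=6y^2+x$. The poles of each solution form at most five arrays indexed by $\N^2$, with one additional pole in an explicit case. A pole can escape to infinity under deformation precisely at the truncated solutions. This proves the equivalence of Boutroux's two definitions of truncation, a problem posed by Duistermaat and Joshi. We determine the group by which the poles are permuted along loops of solutions. It has five explicit generators and contains every finite permutation, so the poles of the general solution are algebraically independent. Finally, we show that Boutroux's period equations locate every pole of every solution, with an error that is bounded in Boutroux's coordinate by an absolute constant.
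\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the poles of the solutions of the first Painlev\'e equation
\begin{equation}\label{PI}
\frac{d^2y}{dx^2}=6y^2+x,
\end{equation}
regarded as functions on the space of all solutions. Every solution is meromorphic in $\C$. At a pole $x=a$ it has an expansion
\begin{equation}\label{laurent}
y=(x-a)^{-2}-\tfrac{a}{10}(x-a)^2-\tfrac16(x-a)^3+b\,(x-a)^4+\cdots,
\end{equation}
in which $b$ is arbitrary, and the pair $(a,b)$ determines the solution. For the Weierstrass function the global picture is classical. The poles form a lattice, the modular group permutes them when the invariants describe loops, and poles are lost exactly at the trigonometric and rational degenerations. Our aim is to find what replaces these three facts for Equation (\ref{PI}).

The question goes back to Boutroux \cite{Bou}. He showed that, in the variable $z=\frac45x^{5/4}$, the poles lie asymptotically on slowly varying lattices in five sectors. He also considered one pole as a many-valued function of another, and he gave two definitions of \emph{truncated} solutions. By the first, a solution is truncated if some pole runs off to infinity as that solution is approached. By the second, it is truncated if it tends to an equilibrium of the autonomous limit equation along a certain ray. In their study of Okamoto's space \cite{Ok} in Boutroux coordinates, Duistermaat and Joshi \cite[\S 5.2]{DJ} made the first definition precise. They observed that Boutroux never connected the two, and they posed the problem of doing so.

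Much is now known about a fixed solution as $x\to\infty$. The modulated elliptic behaviour was described by Joshi and Kruskal \cite{JK} and expressed in terms of Stokes multipliers by Kapaev and Kitaev \cite{KK}. The poles near the edge of a pole-free sector were studied in \cite{CC,CCH,DJ}. The tritronqu\'ee solution was shown in \cite{CHT} to have no poles in the whole of its sector. For recent work on formal expansions and their summation, see \cite{AMNO,IILZ}. The asymptotic estimates in this literature have constants that depend on the solution, and so they do not follow a given pole through the space of solutions.

An exact approach is due to Masoero \cite{M1,M3}. He identified the poles of a solution with cubic oscillators having prescribed Stokes data, and hence with Nevanlinna's coverings of the sphere with five logarithmic branch points \cite{Nev}. For the tritronqu\'ee solution he obtained labels by pairs of integers and an asymptotic localization \cite{M2}. Eremenko and Gabrielov \cite{EG} used the action of braid groups on such coverings to prove that spectral loci of anharmonic oscillators are irreducible. Gupta and Mj \cite{GM} extended Thurston's grafting coordinates to polynomial Schwarzian derivatives. Combining the results of Masoero and of Gupta and Mj gives an explicit list of the poles of every solution (Theorem \ref{enum}). Starting from this list, we prove three theorems.
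\begin{itemize}
\item[i)] Boutroux's two definitions are equivalent. Away from the truncated solutions, the poles form an unbranched covering of the space of solutions (Theorem \ref{equiv}).
\item[ii)] The monodromy group of this covering is generated by five explicit shifts of half-planes of poles. Its second derived subgroup is the group of all finite permutations of the poles (Theorem \ref{group}).
\item[iii)] Every pole of every solution is located by Boutroux's period equations, with an explicit error term and an absolute constant (Theorem \ref{location}). Neither the pole nor the Stokes multipliers are restricted in any way.
\end{itemize}
To the best of our knowledge these three results are new. We do not compute the constant in iii), and we treat only the first Painlev\'e equation.

\subsection{Outline of the paper}
In \S\ref{oscsec} we recall the correspondence between poles and cubic oscillators. In \S\ref{arraysec} we introduce coordinates on the space of poles and enumerate the poles of each solution. The problem of Duistermaat and Joshi is solved in \S\ref{truncsec}. The monodromy group is computed in \S\ref{monosec}, where we also deduce that the poles satisfy no algebraic relation. The estimate for the location of the poles is proved in \S\ref{locsec}. The only results on Equation (\ref{PI}) that we take from the literature are collected in \S\ref{oscsec}.

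\subsection{Notation}
We write $\N=\{0,1,2,\dots\}$. The indices $j,k,l$ lie in $\Z/5\Z$. The branch $\Log$ of the logarithm has imaginary part in $[0,2\pi)$. The letters $C,c$ denote positive absolute constants, and $X\asymp Y$ means $cY\le X\le CY$. By a \emph{pole} we mean either the point $a$ or the pair $(a,b)$ in (\ref{laurent}).

\section{The poles and the cubic oscillator}\label{oscsec}
In this section, we recall how the solution with a given pole is recognized from a linear differential equation.

Let $\Sol$ be the complex surface of all solutions of (\ref{PI}). The Painlev\'e flow identifies Okamoto's space with $\C\times\Sol$. The poles form a closed hypersurface in it, which has coordinates $(a,b)$ and is transversal to the flow; see \cite{Ok} and \cite[\S 3]{DJ}. Write $\Pi(a,b)\in\Sol$ for the solution (\ref{laurent}). Then $\Pi:\C^2\to\Sol$ is locally biholomorphic, and
\begin{equation}\label{closed}
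(a,b)\mapsto (a,\Pi(a,b))\quad\text{is a closed embedding of $\C^2$ in $\C\times\Sol$.}
\end{equation}
The fibre $\Pi^{-1}(y)$ is the set of poles of $y$.

To $(a,b)$ we attach the equation
\begin{equation}\label{osc}
\frac{d^2\psi}{d\lambda^2}=Q\,\psi,\qquad Q(\lambda)=4\lambda^3+2a\lambda-28b .
\end{equation}
For each $k$ it has a solution $\psi_k$, entire in $(\lambda,a,b)$, which decays along the ray $\arg\lambda=2\pi k/5$. On closed subsectors of $|\arg\lambda-2\pi k/5|<3\pi/5$ we have
\begin{equation}\label{sibuya}
\psi_k=\lambda^{-3/4}e^{-\Theta}\bigl(1+O(\lambda^{-3/2})\bigr),\qquad
\Theta=\tfrac45\lambda^{5/2}+a\lambda^{1/2}+14b\lambda^{-1/2},
\end{equation}
locally uniformly in $(a,b)$, with the branch for which $\lambda^{5/2}>0$ on that ray \cite{Sib}. The quotient $f$ of two independent solutions is a locally univalent meromorphic function with Schwarzian derivative $-2Q$. Let $p_k$ be its limit along the $k$-th ray. Since $\psi_k$ and $\psi_{k+1}$ are independent, $p_k\ne p_{k+1}$. The cross ratios
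\begin{equation}\label{sj}
s_j=\frac{(p_{2j+3}-p_{2j})(p_{2j+2}-p_{2j+1})}{(p_{2j+1}-p_{2j})(p_{2j+3}-p_{2j+2})}
\end{equation}
are therefore finite. Up to constant factors and numbering they are the Stokes multipliers of (\ref{osc}), and they satisfy
\begin{equation}\label{pent}
s_{j-1}s_{j+1}=1+s_j .
\end{equation}

We use the following results of isomonodromy theory. See \cite{KK,PS} for the Riemann--Hilbert correspondence, \cite{M1,M3} for its restriction to the poles, and \cite{Kap} for the last statement.

\begin{theorem}\label{RH}
There is a biholomorphic map $y\mapsto(s_j(y))$ from $\Sol$ onto the surface (\ref{pent}) in $\C^5$ such that $s_j(\Pi(a,b))$ is given by (\ref{sj}). A solution is truncated, in the sense of convergence to an equilibrium, if and only if one of its $s_j$ vanishes. It is tritronqu\'ee if and only if two of them vanish.
\end{theorem}

Let $\Sol^\circ=\{s_0s_1s_2s_3s_4\ne0\}$ be the set of solutions that are not truncated. By (\ref{pent}), the pair $(s_j,s_{j+1})$ is a coordinate system wherever $s_js_{j+1}\neq0$. Also by (\ref{pent}), $s_j=0$ implies $s_{j-1}=s_{j+1}=-1$.

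\section{The five arrays of poles}\label{arraysec}
In this section, we divide the $(a,b)$-space into five chambers, on each of which $\Pi$ is an exponential map.

A \emph{round disc} is an open set $D$ in the $\lambda$-plane which $f$ maps bijectively onto a round disc of the Riemann sphere. A boundary point of $f(D)$ at which the inverse map does not extend is an \emph{ideal point} of $D$. At such a point the inverse tends to infinity in one of the five sectors, and we call the point the vertex $k$ accordingly. The discs with at least two ideal points are the maximal ones. The \emph{core} of a maximal disc is the convex hull of its ideal points in the hyperbolic metric of the disc. The following form of Thurston's grafting theorem is due to Gupta and Mj \cite{GM}; for the decomposition into cores, see \cite{KP}.

\begin{theorem}\label{graft}
Take an ideal hyperbolic pentagon with vertices labelled counterclockwise by $\Z/5\Z$, and at most two non-crossing diagonals with weights $\theta>0$. Cut along each of these diagonals and insert a strip $0\le\im w\le\theta$. Attach a half-plane $\im w\ge0$ along each side. Make all identifications by arc length, preserving the shear along the diagonals.

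The resulting surface is the $\lambda$-plane of a unique equation (\ref{osc}). The function $f$ is a M\"obius transform of the upper half-plane coordinate on each hyperbolic piece, and of $e^w$ on each strip or half-plane. The cores are the hyperbolic pieces and the horizontal lines in the strips and half-planes. The map from pentagons with weighted diagonals to $(a,b)\in\C^2$ is a homeomorphism.
\end{theorem}

Let $d_j$ be the diagonal joining the vertices $2j$ and $2j+2$. Its weight $\theta_j\ge0$ is a continuous function of $(a,b)$. The five triangulations of the pentagon are the pairs $\{d_{j-1},d_j\}$. Define the \emph{chamber} $K_j\subset\C^2$ by the condition that all weights other than $\theta_{j-1}$ and $\theta_j$ vanish. On $K_j$ put
\[
\xi=\sigma_j+i\theta_j,\qquad \eta=\sigma_{j-1}+i\theta_{j-1},
\]
where $\sigma_j$ and $\sigma_{j-1}$ are the shears of this triangulation along $d_j$ and $d_{j-1}$. We call $(\xi,\eta)$ the \emph{label} of the pole.

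\begin{lemma}\label{chamber}
The label is a homeomorphism from $K_j$ onto $\{\im\xi\ge0,\ \im\eta\ge0\}$, and it is biholomorphic in the interior. On $K_j$ we have
\begin{equation}\label{exp}
s_j=e^{\xi},\qquad s_{j+1}=e^{-\eta}.
\end{equation}
The wall $K_{j-1}\cap K_j$ is the part of $K_j$ where $\xi$ is real. A point of this wall has the label
\begin{equation}\label{wall}
\bigl(\eta+\log(1+e^\xi),\,-\xi\bigr)
\end{equation}
in $K_{j-1}$.
\end{lemma}
\begin{proof}
An ideal pentagon is determined by its two shears, and these are arbitrary real numbers. The first statement is therefore part of Theorem \ref{graft}.

Place the vertices $2j$, $2j+1$, $2j+2$, $2j+3$ of the pentagon at $0$, $1$, $\infty$, $-e^{\sigma_j}$; this is the definition of $\sigma_j$. Inserting the strip along $d_j$ rotates the image of the triangle containing the last vertex about the origin through the angle $\theta_j$. Hence $p_{2j+3}=-e^{\xi}$, and (\ref{sj}) gives $s_j=e^\xi$. In the quadrilateral defining $s_{j+1}$, the diagonal $d_{j-1}$ joins the second and fourth vertices. A cyclic shift of the four vertices inverts the cross ratio, so $s_{j+1}=e^{-\eta}$.

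Since $\Pi$ is locally biholomorphic, (\ref{exp}) shows that the label is biholomorphic in the interior. Finally, the two entries of (\ref{wall}) have the correct exponentials by (\ref{pent}), and their imaginary parts are the weights $\theta_{j-1}$ and $\theta_{j-2}=0$.
\end{proof}

\begin{theorem}\label{enum}
Let $y$ be any solution of (\ref{PI}). For each $j$ with $s_js_{j+1}\ne0$ and each $(m,n)\in\N^2$, the point of $K_j$ with label
\begin{equation}\label{labels}
\xi=\Log s_j+2\pi i\,m,\qquad \eta=-\Log s_{j+1}+2\pi i\,(n+1)
\end{equation}
is a pole of $y$. These poles are distinct. They are all the poles of $y$, except that there is exactly one more if all $s_j$ are positive.
\end{theorem}
\begin{proof}
The space $\C^2$ is the disjoint union of the five sets $K_j\cap\{\im\eta>0\}$ and the set $K_*$ on which all weights vanish. By Theorem \ref{RH} and (\ref{exp}), a point of $K_j$ is a pole of $y$ if and only if $e^\xi=s_j(y)$ and $e^{-\eta}=s_{j+1}(y)$. The solutions of these equations with $\im\xi\ge0$ and $\im\eta>0$ are those in (\ref{labels}). The set $K_*$ is mapped bijectively onto the set where all $s_j$ are positive.
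\end{proof}

We denote the pole (\ref{labels}) by $(j,m,n)$. A solution in $\Sol^\circ$ has five arrays of poles. A tritronqu\'ee solution has one, with labels $\bigl((2m+1)\pi i,(2n+1)\pi i\bigr)$, in agreement with \cite{M1,M3}. Every other truncated solution has three.

\section{The solutions at which poles are lost}\label{truncsec}
In this section, we prove that Boutroux's two definitions agree.

\begin{definition}\label{lost}
A solution $y_1$ is \emph{truncated in Boutroux's first sense} if there are a path $y_t$, $0\le t\le1$, in $\Sol$ and a pole $a(t)$ of $y_t$, continuous for $t<1$, such that $\limsup_{t\to1}|a(t)|=\infty$.
\end{definition}

In \cite[\S 5.2]{DJ} the path is written in terms of another pole and its Laurent coefficient. These are local coordinates on $\Sol$, so the two formulations are the same.

\begin{lemma}\label{cover}
The map $\Pi:\Pi^{-1}(\Sol^\circ)\to\Sol^\circ$ is a covering.
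\end{lemma}
\begin{proof}
Let $U$ be a ball with compact closure in $\Sol^\circ$, so small that each $\arg s_j$ varies by less than $1$ on $U$. Let $V$ be a component of $\Pi^{-1}(U)$.

The weight $\theta_j$ is congruent modulo $2\pi$ to $\arg s_j$ on $K_j$ and to $-\arg s_{j+2}$ on $K_{j+1}$, and it vanishes elsewhere. Its values on $V$ therefore lie, modulo $2\pi$, in the union of a point and two arcs of length less than $1$. This union is not the whole circle. As $\theta_j$ is continuous and $V$ is connected, $\theta_j$ is bounded on $V$. By (\ref{exp}), the real parts of the labels are bounded on $V$ as well.

Hence $V$ is relatively compact in $\C^2$, and $\Pi:V\to U$ is a proper local homeomorphism. Since $U$ is a ball, it is a homeomorphism.
\end{proof}

\begin{theorem}\label{equiv}
A solution $y_1$ is truncated in Boutroux's first sense if and only if it is truncated in the sense of convergence to an equilibrium.

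More precisely, let $s_j(y_1)=0$, and let $y_t$ be any path which ends at $y_1$ and lies in $\Sol^\circ$ for $t<1$. For $t_0$ close to $1$, every pole of $y_{t_0}$ in $K_{j-1}\cup K_j$ stays in these two chambers and tends to infinity as $t\to1$.
\end{theorem}
\begin{proof}
Suppose that $y_1\in\Sol^\circ$, and let $a(t)$ be a continuous pole of $y_t$. By (\ref{closed}), the coefficient $b(t)$ is continuous too. By Lemma \ref{cover}, $(a(t),b(t))$ converges to a pole of $y_1$. So $y_1$ is not truncated in Boutroux's first sense.

Now let $s_j(y_1)=0$. Then $s_{j\pm1}(y_t)\to-1$, and we choose $t_0$ so that these two numbers are not positive for $t\ge t_0$. By Lemma \ref{cover}, each pole of $y_{t_0}$ can be continued for $t_0\le t<1$. By Theorem \ref{enum}, there are such poles in $K_{j-1}$ and in $K_j$.

A pole can leave $K_{j-1}\cup K_j$ only through the wall $K_{j-2}\cap K_{j-1}$, on which $s_{j-1}>0$, or through the wall $K_j\cap K_{j+1}$, on which $s_{j+1}>0$. It therefore remains in $K_{j-1}\cup K_j$. There, one entry of its label has real part $\pm\log|s_j(y_t)|$, so $(a(t),b(t))$ leaves every compact subset of $\C^2$. Since $y_t$ converges, (\ref{closed}) implies that $|a(t)|\to\infty$.

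Paths of this kind exist because $\Sol^\circ$ is the complement of a curve. Theorem \ref{RH} now gives the first statement.
\end{proof}

\begin{remark}
The surface $\Sol^\circ$ is the moduli space of five distinct labelled points on the sphere, and Lemma \ref{cover} can also be derived from Nevanlinna's theory \cite{Nev}. It shows that Boutroux's many-valued pole function is single-valued on the corresponding Teichm\"uller space. The speed at which the poles escape is found in Corollary \ref{rate}.
\end{remark}

\section{The monodromy of the poles}\label{monosec}
In this section, we determine how the poles are permuted when the solution describes a loop in $\Sol^\circ$.

As base point we take the solution $y_*$ with $s_j=(1-\sqrt5)/2$ for all $j$. By Theorem \ref{enum}, its set of poles is $\Omega=\Z/5\Z\times\N^2$. Define a permutation $g_j$ of $\Omega$ by
\begin{equation}\label{gen}
\begin{aligned}
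(j,m,n)&\mapsto(j,m+1,n),\\
(j-1,m,n)&\mapsto(j-1,m,n-1)\quad\text{if } n\ge1,\\
(j-1,m,0)&\mapsto(j,0,m),
\end{aligned}
\end{equation}
the other three arrays being fixed. The arrays $j-1$ and $j$ together form a half-plane, and $g_j$ slides it by one step along its edge.

\begin{theorem}\label{group}
The monodromy group of the covering in Lemma \ref{cover} is $G=\langle g_0,\dots,g_4\rangle$. Its second derived subgroup $G''$ is the group of all permutations of $\Omega$ which move only finitely many poles.
\end{theorem}
\begin{proof}
\emph{The generators.} As long as no $s_j$ is positive, the labels (\ref{labels}) depend continuously on the solution and are interior to their chambers. The poles then keep their names $(j,m,n)$. Any two of the $s_j$ are independent functions on $\Sol$, so any two of the real hypersurfaces $\{s_j>0\}$ meet in real codimension two. A generic loop therefore crosses these hypersurfaces one at a time.

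Suppose that $s_j$ crosses the positive axis counterclockwise, so that $\Log s_j$ drops by $2\pi i$. In the array $j$, continuity of $\xi$ replaces $m$ by $m+1$. In the array $j-1$, continuity of $\eta$ replaces $n$ by $n-1$ when $n\ge1$. The pole $(j-1,m,0)$ reaches the wall with $2\pi m<\theta_{j-1}<2\pi(m+1)$. By (\ref{wall}), it enters $K_j$ with $\im\xi$ small and with $\im\eta$ in the same interval, so it becomes $(j,0,m)$. The other arrays are unaffected. Thus the crossing acts as $g_j$, and the monodromy group is contained in $G$.

Next consider the real triangle $s_0,s_1\in(-1,0)$, $s_0+s_1<-1$, which contains $y_*$. By (\ref{pent}),
\[
s_2=\frac{1+s_1}{s_0},\qquad s_3=\frac{1+s_0+s_1}{s_0s_1},\qquad s_4=\frac{1+s_0}{s_1}.
\]
All five numbers are negative in the triangle. On the open edge $s_0+s_1=-1$, the function $s_3$ has a simple zero and the other four are still negative. Move in the triangle from $y_*$ towards this edge, go once around the curve $s_3=0$, and return. This loop has exactly one crossing, so it acts as $g_3$. By cyclic symmetry every $g_j$ is realized.

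\emph{Transpositions.} Fix $j$. Place the arrays $j-1$, $j$, $j+1$ in $\Z^2$ by
\[
(j-1,m,n)\mapsto(-1-n,\,m),\qquad (j,m,n)\mapsto(m,n),\qquad (j+1,m,n)\mapsto(n,\,-1-m).
\]
Then $\alpha=g_j$ translates the upper half-plane by $(1,0)$, and $\beta=g_{j+1}$ translates the right half-plane by $(0,-1)$. Each fixes the remaining points. Composing from right to left, one finds that $\gamma=\alpha^{-1}\beta^{-1}\alpha\beta$ is the single infinite cycle
\[
\cdots\to(1,0)\to(0,0)\to(-1,0)\to(-1,1)\to(-1,2)\to\cdots .
\]
Its conjugates $\gamma_0=\alpha\gamma\alpha^{-1}$ and $\gamma_1=\alpha^2\gamma\alpha^{-2}$ are the cycles of the same shape with corners at $(0,0)$ and $(1,0)$. The commutator $\gamma_0^{-1}\gamma_1^{-1}\gamma_0\gamma_1\in G''$ exchanges $(1,0)$ and $(2,0)$ and fixes every other point.

Call two poles equivalent if they are equal or if their transposition lies in $G''$. This is a $G$-invariant equivalence relation. Applying powers of $\gamma_0$ gives $(0,0)\sim(1,0)$ and $(0,q)\sim(0,q+1)$ for $q\ge0$. Applying $\alpha^p\beta^{-q}$ to the first of these pairs gives $(p,q)\sim(p+1,q)$ for all $p\in\Z$ and $q\ge0$. So the arrays $j-1$ and $j$ lie in one class. As $j$ is arbitrary, $G''$ contains every transposition.

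\emph{The reverse inclusion.} By a \emph{ray} we mean a row or a column of an array, up to finite sets. Let $H$ be the group of permutations which, outside a finite set, translate finitely many rays along themselves and fix everything else. By (\ref{gen}), each $g_j$ permutes the rays and preserves their order, so $G$ normalizes $H$. The commutator of $g_j$ and $g_{j+1}$ lies in $H$, and $g_j$ commutes with $g_{j+2}$ because their supports are disjoint. Hence $G'\subset H$. Two elements of $H$ commute outside a finite set, so every element of $G''$ has finite support.
\end{proof}

Thus any finitely many poles can be permuted at will by a loop which returns every other pole to its place. This is in sharp contrast with the additive relations between the poles of an elliptic function.

\begin{corollary}\label{indep}
Let $N\ge1$.
\begin{itemize}
\item[i)] The $N$-tuples of distinct poles of a common solution form a connected closed complex surface in $\C^{2N}$. In particular, the other poles of the solution (\ref{laurent}) are all branches of one analytic function of $(a,b)$.
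\item[ii)] Any $N$ distinct poles $a_1,\dots,a_N$, regarded as germs of functions on $\Sol^\circ$, are algebraically independent over the field of meromorphic functions on $\Sol^\circ$.
\end{itemize}
\end{corollary}
\begin{proof}
Because $\Pi$ is locally biholomorphic, the tuples in i) form a closed submanifold which is locally biholomorphic to $\Sol$. The part over $\Sol^\circ$ is dense. It is connected because $G$ is transitive on $N$-tuples of distinct poles.

A polynomial relation between $a_1,\dots,a_N$ can be continued along loops. It therefore holds for all $N$-tuples of distinct poles of any solution in $\Sol^\circ$ at which its coefficients are finite. A polynomial which vanishes on all $N$-tuples of distinct elements of an infinite subset of $\C$ is zero. This proves ii).
\end{proof}

\begin{remark}
The construction of a transposition as the commutator of two shifts with a common ray is the one familiar from Houghton's groups \cite{Hou}.
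\end{remark}

\section{The location of the poles}\label{locsec}
In this section, we estimate the position of a pole in terms of its label. The method is to compare two scalings: the multiplication of the label by $T>0$, and the weighted homogeneous scaling $(a,b)\mapsto(T^{4/5}a,T^{6/5}b)$. They differ only on the hyperbolic part of the surface in Theorem \ref{graft}, whose area is always $3\pi$.

\subsection{The period equations}
Fix $j$ and a label with $\im\xi>0$ and $\im\eta>0$. The hyperbolic pieces are then three ideal triangles. On each side of each triangle, mark the foot of the perpendicular from the opposite vertex. Normalize the coordinate $w$ on each strip and half-plane so that it vanishes at the marked point on the line $\im w=0$. The marked points on the upper edges of the two strips are then $w=\xi$ and $w=\eta$.

Now glue the same strips and half-planes to each other without the triangles, identifying the three marked points of each triangle. This gives a plane on which $\frac14dw^2$ is a quadratic differential with three simple zeros. There is a unique coordinate $\lambda$ in which it equals $Q^0d\lambda^2$, where
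\[
Q^0=4\lambda^3+2A\lambda-28B,
\]
and in which the vertex $k$ lies in the direction $2\pi k/5$. By construction,
\begin{equation}\label{periods}
\oint_{\Gamma_1}\sqrt{Q^0}\,d\lambda=\xi,\qquad \oint_{\Gamma_2}\sqrt{Q^0}\,d\lambda=\eta,
\end{equation}
where $\Gamma_1$ and $\Gamma_2$ surround the segments joining the zeros across the two strips. For purely imaginary labels these are Boutroux's equations. Put
\[
r=\bigl(|A|^6+|B|^4\bigr)^{1/12},
\]
and let $\delta$ be the least distance between two of the three roots of $Q^0$. The greatest such distance is $\asymp r$.

\begin{theorem}\label{location}
The functions $A$ and $B$ extend continuously to all labels, and $r\asymp(|\xi|+|\eta|)^{2/5}$. There is an absolute constant $C$ such that the pole $(a,b)$ with label $(\xi,\eta)$ satisfies
\begin{equation}\label{main}
|a-A|\le\frac{C}{1+r^{1/2}+(r\delta)^{2/3}},\qquad |b-B|\le C\,(1+r)^{1/2}.
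\end{equation}
\end{theorem}

Together with Theorem \ref{enum}, this locates every pole of every solution. Since $|A|\le r^2$, the error in Boutroux's variable $z=\frac45x^{5/4}$ is bounded by an absolute constant. In that variable the periods of the limiting elliptic functions are generically of order one. Where $\delta\asymp r$, the error in $z$ is $O(|z|^{-1/3})$. The theorem applies equally on the boundaries of the five sectors and for arbitrarily large or small Stokes multipliers.

\subsection{Two estimates}
Put
\[
R=\bigl(1+|a|^6+|b|^4\bigr)^{1/12},\qquad \Delta(a,b)=a^3+2646\,b^2 .
\]
Up to a constant factor, $\Delta$ is the discriminant of $Q$. Let $\rho\,|d\lambda|$ be the hyperbolic metric on the three triangles.

\begin{lemma}\label{rho}
At every point of the triangles,
\[
R\le C\rho^4,\qquad |\lambda|\le CR^{1/2}\rho^2,\qquad |\Delta(a,b)|\le CR^2\rho^6 .
\]
\end{lemma}
\begin{proof}
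A triangle is the core of a round disc $D$, and $\rho$ is the density of the hyperbolic metric of $D$. By Koebe's theorem, $D$ contains the Euclidean disc with centre $\lambda$ and radius $1/(2\rho)$. The function $f$ is univalent there. The Kraus--Nehari bound for the Schwarzian derivative and Cauchy's estimates give
\begin{equation}\label{nehari}
|Q^{(i)}(\lambda)|\le C\rho^{\,i+2},\qquad i=0,1,2,3 .
\end{equation}
Taking $i=3,2,1,0$ in turn, we find $\rho\ge c$, $|\lambda|\le C\rho^4$, $|a|\le C\rho^8$ and $|b|\le C\rho^{12}$. This is the first inequality.

Choose an absolute constant $C_0\ge1$ such that $|Q(\lambda)|\ge|\lambda|^3$ for $|\lambda|\ge C_0R$. For such $\lambda$ we have $\rho^2\ge c|\lambda|^3$, and the other two inequalities follow, since $|\Delta|\le CR^6$.

For $|\lambda|\le C_0R$ the second inequality follows from the first. For the third, write the discriminant in terms of the Taylor coefficients of $Q$ at $\lambda$. Each of its terms is divisible by $Q'(\lambda)^2$ or by $Q(\lambda)$, and $|Q^{(i)}(\lambda)|\le CR^{3-i}$. Hence
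\[
|\Delta|\le C\bigl(R^2|Q'(\lambda)|^2+R^3|Q(\lambda)|\bigr)\le C\bigl(R^2\rho^6+R^3\rho^2\bigr)\le CR^2\rho^6 .\qedhere
\]
\end{proof}

From now on a dot denotes the derivative $T\,d/dT$ along the ray of labels $T(\xi,\eta)$, taken at fixed $\lambda$.

\begin{lemma}\label{euler}
In the interior of $K_j$ we have
\[
\bigl|\dot a-\tfrac45a\bigr|\le C\sup\rho^{-2},\qquad \bigl|\dot b-\tfrac65b\bigr|\le C\sup|\lambda|\rho^{-2},
\]
where the suprema are taken over the three triangles.
\end{lemma}
\begin{proof}
We define a homeomorphism from the $\lambda$-plane with label $(\xi,\eta)$ to the one with label $T(\xi,\eta)$. On the strips and half-planes it is $w\mapsto Tw$. On the triangles it is Thurston's stretch map \cite{Th}, which we recall.

Let $h$ be a coordinate in which a triangle has vertices $0,1,\infty$. The three horocycles through the marked points cut it into three cusps and a central region. On the cusp $\im h\ge1$, the map keeps $\operatorname{Re}h$ and replaces $\im h$ by $(\im h)^T$. It is defined symmetrically on the other two cusps, and it is the identity on the central region. Along each side it multiplies the distance from the marked point by $T$, so the definitions fit together.

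Let $v(\lambda)$ be the derivative of this homeomorphism at $T=1$. The functions $e^w$ and $h$ are M\"obius transforms of $f$ determined by the $p_k$, so they depend holomorphically on the label. Thus $v$ is continuous and piecewise smooth, and
\begin{equation}\label{v}
v=\frac{w-\dot w}{w'}\quad\text{on the strips and half-planes},\qquad
v=\frac{\chi(h)-\dot h}{h'}\quad\text{on the triangles}.
\end{equation}
Here a prime means $d/d\lambda$. The field $\chi$ equals $i\,\im h\,\log\im h$ on the cusp $\im h\ge1$ and vanishes on the central region.

It follows that $v$ is holomorphic outside the nine cusps. On a cusp,
\[
|\partial v/\partial\bar\lambda|=|\partial\chi/\partial\bar h|=\tfrac12(1+\log\im h).
\]
The integral of this quantity over the cusp, against hyperbolic area, is $\frac12\int_1^\infty(1+\log u)\,u^{-2}du=1$. Euclidean area is $\rho^{-2}$ times hyperbolic area. By Green's formula and Lemma \ref{rho}, the limits
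\begin{equation}\label{green}
I_\nu=\lim_{t\to\infty}\oint_{|\lambda|=t}\bigl(v-\tfrac25\lambda\bigr)\lambda^\nu\,d\lambda,\qquad \nu=0,1,
\end{equation}
exist and satisfy $|I_\nu|\le18\sup|\lambda|^\nu\rho^{-2}$.

It remains to compute these limits. In the rest of this proof the label is fixed, and the constants in the $O$-terms may depend on it. On a strip or half-plane with vertices $k$ and $l$, the function $e^{\pm w}$ is a constant multiple of $\psi_k/\psi_l$. For the half-planes $l=k+1$, and (\ref{sibuya}) applies to both solutions. At the end $k$ of a strip, $\psi_l$ is a nonzero multiple of $\psi_{k+1}$ plus a multiple of $\psi_k$. In both cases
\[
w=\pm2\Theta+\text{const}+O(\lambda^{-3/2})\quad\text{as }\lambda\to\infty .
\]
By Cauchy's estimates this expansion may be differentiated with respect to $\lambda$ and to the label. Substitution in (\ref{v}) gives
\begin{equation}\label{vexp}
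v-\tfrac25\lambda=\tfrac12\bigl(\tfrac45a-\dot a\bigr)\lambda^{-1}+\kappa\,\lambda^{-3/2}+7\bigl(\tfrac65b-\dot b\bigr)\lambda^{-2}+O(\lambda^{-3}),
\end{equation}
where the constant $\kappa$ depends on the half-plane or the end of the strip.

The edges of the half-planes satisfy $\im\Theta=O(1)$. So the five half-planes cover the circle $|\lambda|=t$ apart from arcs of length $O(t^{-3/2})$, situated at $\arg\lambda=2\pi k/5+O(t^{-2})$. On the parts of these arcs which lie in the strips, $v-\frac25\lambda=O(t^{-1})$. In a cusp at the vertex $k$, the coordinate $h$ is the quotient of a dominant solution by $\psi_k$. There (\ref{sibuya}) and (\ref{v}) give $v=O(t)$, on an arc of exponentially small length. Hence the omitted arcs do not contribute to (\ref{green}).

For $\nu=0$ we obtain $I_0=\pi i(\frac45a-\dot a)$. For $\nu=1$ the integral in (\ref{green}) equals
\[
14\pi i\bigl(\tfrac65b-\dot b\bigr)+\kappa' t^{1/2}+o(1),
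\]
where $\kappa'$ is a constant arising from the terms $\kappa\lambda^{-3/2}$. Since the limit exists, $\kappa'=0$. The bounds for $I_0$ and $I_1$ now give the lemma.
\end{proof}

\subsection{Integration along the rays}
\begin{proof}[Proof of Theorem \ref{location}]
\emph{Step 1: the homogeneous limit.} Take an interior label, and write $a(T)$, $b(T)$, $R(T)$ for the values at $T(\xi,\eta)$. Lemmas \ref{rho} and \ref{euler} give
\begin{equation}\label{ode}
\bigl|\dot a-\tfrac45a\bigr|\le CR^{-1/2},\qquad \bigl|\dot b-\tfrac65b\bigr|\le CR^{1/2}.
\end{equation}
Put $M=R^{5/2}$. Its derivatives with respect to $a$ and $b$ are at most $CR^{1/2}$ and $CR^{-1/2}$. Its derivative along the weighted homogeneous scaling differs from $M$ by at most $1$. Hence $|\dot M-M|\le C$. So $M(T)/T$ has a limit $M_\infty$ as $T\to\infty$, and $|M(T)-TM_\infty|\le C$.

By (\ref{ode}), the limits
\[
A^*=\lim_{T\to\infty}T^{-4/5}a(T),\qquad B^*=\lim_{T\to\infty}T^{-6/5}b(T)
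\]
exist. They are homogeneous in the label, of degrees $4/5$ and $6/5$. With $r^*=(|A^*|^6+|B^*|^4)^{1/12}$ we have $M_\infty=(r^*)^{5/2}$, and therefore
\begin{equation}\label{RT}
R(T)\asymp1+T^{2/5}r^* .
\end{equation}
Integrating (\ref{ode}) from $T=1$ to $\infty$ yields
\begin{equation}\label{first}
|a-A^*|\le C(1+r^*)^{-1/2},\qquad |b-B^*|\le C(1+r^*)^{1/2}.
\end{equation}

Applied at $T(\xi,\eta)$, these bounds show that the limits defining $A^*$ and $B^*$ are uniform on bounded sets of interior labels. Since $a$ and $b$ are continuous on $K_j$, the functions $A^*$ and $B^*$ extend continuously to all labels, and (\ref{RT}) and (\ref{first}) persist. If $r^*$ vanished at a nonzero label, (\ref{RT}) would make $(a,b)$ bounded along the corresponding ray, contrary to Lemma \ref{chamber}. By homogeneity and compactness, $r^*\asymp(|\xi|+|\eta|)^{2/5}$.

\emph{Step 2: identification of the limit.} We show that $(A^*,B^*)=(A,B)$ at every interior label $(\xi,\eta)$. Consider the poles $P_T=(T^{4/5}A,T^{6/5}B)$ for large $T$. After the substitution $\lambda\mapsto T^{2/5}\lambda$, their equation (\ref{osc}) becomes $\psi''=T^2Q^0\psi$.

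Take one of the two strips of $Q^0$, with vertices $k,l$ and flat coordinate $w$. The Liouville--Green approximation \cite[Ch.~6]{Olv} holds for $\psi_k$ and $\psi_l$ uniformly on any narrower strip. Thus $\log(\psi_k/\psi_l)=\pm Tw+\text{const}+o(1)$ there. For large $T$, this function maps a subdomain bijectively onto a horizontal strip of width greater than $\pi$. Each substrip of width $\pi$ is a round disc with ideal points $k$ and $l$. There are infinitely many such discs, so by Theorem \ref{graft} the diagonal joining $k$ and $l$ has positive weight. Hence $P_T$ lies in the interior of $K_j$.

Let $(\xi_T,\eta_T)$ be its label. The same approximation, applied to the Wronskians in (\ref{sj}), gives the standard formulas
\[
s_j=e^{\pm T\xi}(c_1+o(1)),\qquad s_{j+1}=e^{\pm T\eta}(c_2+o(1)),
\]
with nonzero constants $c_1,c_2$; see \cite{All,BM}. Now $\xi_T$ and $\eta_T$ are continuous in $T$ and have positive imaginary parts. So (\ref{exp}) implies that $(\xi_T,\eta_T)=T(\xi,\eta)+O(1)$. Apply (\ref{first}) to $P_T$, divide by $T^{4/5}$ and $T^{6/5}$ respectively, and let $T\to\infty$. By the homogeneity and continuity of $A^*$ and $B^*$, we obtain $A=A^*$ and $B=B^*$. In particular $r=r^*$.

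\emph{Step 3: the term $(r\delta)^{2/3}$.} By continuity we may again assume that the label is interior. If $\delta^2r^{1/2}$ is less than an absolute constant $C_1$, then $(r\delta)^{2/3}\le Cr^{1/2}$, and (\ref{main}) follows from (\ref{first}).

Suppose that $\delta^2r^{1/2}\ge C_1$. If $C_1$ is large, then $r\ge1$. We have $|\Delta(A,B)|\asymp r^4\delta^2$. For $T\ge1$, the estimates (\ref{RT}) and (\ref{first}) give
\[
\bigl|\Delta(a(T),b(T))-T^{12/5}\Delta(A,B)\bigr|\le C\,T^{7/5}r^{7/2}.
\]
For a sufficiently large $C_1$, it follows that $|\Delta(a(T),b(T))|\ge c\,T^{12/5}r^4\delta^2$. The last inequality of Lemma \ref{rho} now shows that $\rho^{-2}\le C(r\delta)^{-2/3}$ along the whole ray $T\ge1$. By Lemma \ref{euler},
\[
|a-A|\le\int_1^\infty T^{-4/5}\bigl|\dot a-\tfrac45a\bigr|\,\frac{dT}{T}\le C(r\delta)^{-2/3}.
\]
Together with (\ref{first}), this proves (\ref{main}).
\end{proof}

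\begin{corollary}\label{rate}
In Theorem \ref{equiv}, suppose that a continuous branch of $\arg s_j(y_t)$ is bounded. Then each of the escaping poles in $K_{j-1}\cup K_j$ satisfies
\[
\tfrac45\,24^{1/4}\,|a(t)|^{5/4}\sim\log\frac1{|s_j(y_t)|}\qquad\text{as }t\to1 .
\]
\end{corollary}
\begin{proof}
Put $L=-\log|s_j(y_t)|$. Since $s_{j\pm1}\to-1$ and $\arg s_j$ is bounded, the label is $(-L,0)+O(1)$ in $K_j$ and $(0,L)+O(1)$ in $K_{j-1}$. By Theorem \ref{location} and homogeneity, it suffices to compute $|A|$ at the labels $(-1,0)$ and $(0,1)$.

At these labels two roots of $Q^0$ coincide, so $Q^0=4(\lambda-u)^2(\lambda+2u)$ and $A=-6u^2$. The remaining period has modulus
\[
1=\Bigl|\,2\int_{-2u}^{u}\sqrt{Q^0}\,d\lambda\,\Bigr|=\tfrac{16}{15}\,|3u|^{5/2}=\tfrac45\,24^{1/4}|A|^{5/4}.\qedhere
\]
\end{proof}

\begin{remark}
The left hand side in Corollary \ref{rate} is the modulus of the variable in which the linearization at the equilibrium has eigenvalues $\pm1$; see \cite[\S 5]{DJ}. The two definitions of truncation are thus linked quantitatively. Measured in that variable, the lost poles recede by the logarithm of the vanishing Stokes multiplier.
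\end{remark}

\begin{remark}
For projective structures on a closed surface, Dumas \cite{Dum} compared the Schwarzian derivative with the quadratic differential determined by the grafting lamination. Theorem \ref{location} is a statement of the same kind for the cubic oscillator, obtained by a different method. The only asymptotic analysis in a large parameter in its proof is the qualitative identification in Step~2. The uniform constant comes from the univalence estimate (\ref{nehari}) and the finite area of the ideal triangles.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AMNO} M. Alameddine, O. Marchal, N. Nikolaev and N. Orantin, \emph{The WKB Riemann--Hilbert problem for the Painlev\'e I system}, arXiv:2610.20123.
\bibitem{All} D. G. L. Allegretti, \emph{Voros symbols as cluster coordinates}, J. Topol. \textbf{12} (2019), 1031--1068.
\bibitem{Bou} P. Boutroux, \emph{Recherches sur les transcendantes de M. Painlev\'e et l'\'etude asymptotique des \'equations diff\'erentielles du second ordre}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{30} (1913), 255--375.
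\bibitem{BM} T. Bridgeland and D. Masoero, \emph{On the monodromy of the deformed cubic oscillator}, Math. Ann. \textbf{385} (2023), 193--258.
\bibitem{CC} O. Costin and R. D. Costin, \emph{On the formation of singularities of solutions of nonlinear differential systems in antistokes directions}, Invent. Math. \textbf{145} (2001), 425--485.
\bibitem{CCH} O. Costin, R. D. Costin and M. Huang, \emph{Tronqu\'ee solutions of the Painlev\'e equation PI}, Constr. Approx. \textbf{41} (2015), 467--494.
\bibitem{CHT} O. Costin, M. Huang and S. Tanveer, \emph{Proof of the Dubrovin conjecture and analysis of the tritronqu\'ee solutions of $P_I$}, Duke Math. J. \textbf{163} (2014), 665--704.
\bibitem{DJ} J. J. Duistermaat and N. Joshi, \emph{Okamoto's space for the first Painlev\'e equation in Boutroux coordinates}, Arch. Ration. Mech. Anal. \textbf{202} (2011), 707--785; arXiv:1010.5563.
\bibitem{Dum} D. Dumas, \emph{The Schwarzian derivative and measured laminations on Riemann surfaces}, Duke Math. J. \textbf{140} (2007), 203--243.
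\bibitem{EG} A. Eremenko and A. Gabrielov, \emph{Analytic continuation of eigenvalues of a quartic oscillator}, Comm. Math. Phys. \textbf{287} (2009), 431--457.
\bibitem{GM} S. Gupta and M. Mj, \emph{Meromorphic projective structures, grafting and the monodromy map}, Adv. Math. \textbf{383} (2021), 107673.
\bibitem{Hou} C. H. Houghton, \emph{The first cohomology of a group with permutation module coefficients}, Arch. Math. \textbf{31} (1978), 254--258.
\bibitem{IILZ} N. Iorgov, K. Iwaki, O. Lisovyy and Yu. Zhuravlov, \emph{Many-faced Painlev\'e I: irregular conformal blocks, topological recursion, and holomorphic anomaly approaches}, arXiv:2505.16803.
\bibitem{JK} N. Joshi and M. D. Kruskal, \emph{The Painlev\'e connection problem: an asymptotic approach. I}, Stud. Appl. Math. \textbf{86} (1992), 315--376.
\bibitem{Kap} A. A. Kapaev, \emph{Quasi-linear Stokes phenomenon for the Painlev\'e first equation}, J. Phys. A \textbf{37} (2004), 11149--11167.
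\bibitem{KK} A. A. Kapaev and A. V. Kitaev, \emph{Connection formulae for the first Painlev\'e transcendent in the complex domain}, Lett. Math. Phys. \textbf{27} (1993), 243--252.
\bibitem{KP} R. S. Kulkarni and U. Pinkall, \emph{A canonical metric for M\"obius structures and its applications}, Math. Z. \textbf{216} (1994), 89--129.
\bibitem{M1} D. Masoero, \emph{Poles of int\'egrale tritronqu\'ee and anharmonic oscillators. A WKB approach}, J. Phys. A \textbf{43} (2010), 095201.
\bibitem{M2} D. Masoero, \emph{Poles of int\'egrale tritronqu\'ee and anharmonic oscillators. Asymptotic localization from WKB analysis}, Nonlinearity \textbf{23} (2010), 2501--2507.
\bibitem{M3} D. Masoero, \emph{Painlev\'e I, coverings of the sphere and Belyi functions}, Constr. Approx. \textbf{39} (2014), 43--74.
\bibitem{Nev} R. Nevanlinna, \emph{\"Uber Riemannsche Fl\"achen mit endlich vielen Windungspunkten}, Acta Math. \textbf{58} (1932), 295--373.
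\bibitem{Ok} K. Okamoto, \emph{Sur les feuilletages associ\'es aux \'equations du second ordre \`a points critiques fixes de P. Painlev\'e}, Japan. J. Math. \textbf{5} (1979), 1--79.
\bibitem{Olv} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, New York, 1974.
\bibitem{PS} M. van der Put and M.-H. Saito, \emph{Moduli spaces for linear differential equations and the Painlev\'e equations}, Ann. Inst. Fourier \textbf{59} (2009), 2611--2667.
\bibitem{Sib} Y. Sibuya, \emph{Global Theory of a Second Order Linear Ordinary Differential Equation with a Polynomial Coefficient}, North-Holland, Amsterdam, 1975.
\bibitem{Th} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.
\end{thebibliography}

\end{document}
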